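\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ezero}{\mathbb{E}_0}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\from}{\colon}
\newcommand{\symdiff}{\mathbin{\triangle}}
\newcommand{\cat}{{}^\smallfrown}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We construct continuum-many pairwise incomparable countable Borel
equivalence relations, each an immediate successor of $\Ezero$ under both
Borel reducibility and measure reducibility. Consequently, every basis for
the non-hyperfinite countable Borel equivalence relations under Borel
reducibility has cardinality at least the continuum. This extends the
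anti-basis theorem of Conley and Miller from measure reducibility to Borel
reducibility, and answers their question on the existence of successors.
\end{abstract}

\title[Minimal non-hyperfinite equivalence relations]
{Minimal non-hyperfinite countable Borel equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\part*{Introduction}

The Borel reducibility hierarchy begins with a chain. By the dichotomies of
Silver \cite{Silver} and Harrington--Kechris--Louveau \cite{HKL}, the
relations with countably many classes are followed by equality on the
reals, and then by the relation $\Ezero$ of eventual agreement on $2^\N$.
The relations $\mathbb{E}_1$ and $\Ezero^\N$ lie immediately above $\Ezero$
\cite{KL,HK}, but neither is reducible to a countable Borel equivalence
relation. The countable relations above $\Ezero$ contain large antichains
\cite{AK,Hjorth}. It has remained open whether one of them is least, and
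whether any of them is minimal.

Conley and Miller \cite{CM} studied these questions for the coarser notion
of measure reducibility. Their main theorem is that the
non-measure-hyperfinite countable Borel equivalence relations have no
countable basis in that sense. With the axiom of choice, their proof rules
out every basis of size less than the continuum.

Their work leaves two problems. The first is to obtain the theorem for
Borel reducibility. It is not known whether measure hyperfiniteness implies
hyperfiniteness, and arguments that discard null sets cannot exclude a
single measure-hyperfinite, non-hyperfinite relation lying below all
non-hyperfinite ones. The second is whether $\Ezero$ has any successor
under measure reducibility. Several results of \cite{CM} describe such
successors, but none is produced there.

We solve both problems by constructing measure-preserving actions of a free
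group whose orbit equivalence relations are hyperfinite on exactly the null
Borel sets.

\section*{Basic notions}

All equivalence relations are Borel and live on standard Borel spaces. One
is \emph{countable} or \emph{finite} if its classes are, and
\emph{hyperfinite} if it is the union of an increasing sequence of finite
ones. It is \emph{treeable} if its classes are the components of an acyclic
Borel graph.

A \emph{homomorphism} from $E$ to $F$ is a map $\phi$ for which
$x \mathrel{E} y$ implies $\phi(x) \mathrel{F} \phi(y)$. It is a
\emph{reduction} if the converse also holds. We write $E \le_B F$ when
there is a Borel reduction, and call $E$ \emph{smooth} if it is Borel
reducible to equality on $2^\N$. A \emph{weak Borel reduction} between
countable relations is a countable-to-one Borel homomorphism.

We call $E$ \emph{measure reducible} to $F$ if every Borel probability
measure on the domain of $E$ has a conull Borel set $C$ with
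$E \res C \le_B F$. Likewise, $E$ is \emph{measure hyperfinite} if every
such measure has a conull Borel set on which $E$ is hyperfinite.

\section*{Bases}

A \emph{basis} for a quasi-ordered class is a subclass containing a lower
bound for each member of the class.

\begin{introtheorem} \label{intro:bases}
Every basis for the non-hyperfinite countable Borel equivalence relations
under Borel reducibility has cardinality at least $2^{\aleph_0}$. The same
holds under weak Borel reducibility.
\end{introtheorem}

Thus no dichotomy characterizes non-hyperfiniteness by the Borel
reducibility of one of countably many fixed obstructions.

\section*{Successors}

We say that $E$ is a \emph{successor of $\Ezero$ under Borel reducibility}
if it lies strictly above $\Ezero$ and every $F \le_B E$, countable or not,
satisfies $F \le_B \Ezero$ or $E \le_B F$. Successors under measure
reducibility are defined in the same way, with $F$ ranging over countable
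relations.

We associate with each infinite set $A \subseteq \N$ a treeable countable
Borel equivalence relation $E_A$. It is induced by the free group of rank
two, acting on the free part of a product of finite sets, and it has an
ergodic invariant probability measure $\mu_A$.

\begin{introtheorem} \label{intro:successors}
Each $E_A$ is a successor of $\Ezero$ under both Borel reducibility and
measure reducibility.
\end{introtheorem}

A basis under either notion must therefore contain a copy of every $E_A$,
up to bi-reducibility. Theorem \ref{intro:successors} follows from the next
result by an absorption argument from \cite[Part 2, \S4]{CM}.

\begin{introtheorem} \label{intro:null}
The restriction of $E_A$ to a Borel set is hyperfinite if and only if that
set is $\mu_A$-null.
\end{introtheorem}

\section*{Antichains}

The relations $E_A$ are incomparable in a strong sense.

\begin{introtheorem} \label{intro:antichains}
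Suppose that $A, B \subseteq \N$ are infinite. Then some non-hyperfinite
countable Borel equivalence relation is weakly Borel reducible to both
$E_A$ and $E_B$ if and only if $A \symdiff B$ is finite.
\end{introtheorem}

\section*{Initial segments}

Disjoint unions of our examples give a part of the hierarchy that can be
described completely.

\begin{introtheorem} \label{intro:segments}
The Borel bi-reducibility classes of non-smooth countable Borel equivalence
relations have a downward closed subset isomorphic to
$(\N \cup \{\aleph_0\})^\N$ under the coordinatewise order.
\end{introtheorem}

\section*{Methods and earlier work}

Greb\'ik and Lutz \cite{GL} proposed obtaining a successor under measure
reducibility from an action with lossless expansion, with limits of random
finite graphs among the candidates. To our knowledge their approach has
remained conditional. We do not use lossless expansion, but the idea of
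looking at such limits is theirs. What we need from random finite actions
is the strong convergence theorem of Bordenave and Collins \cite{BC}.

The proof of Theorem \ref{intro:null} is guided by the Hellinger-distance
criteria for absolute continuity \cite{Kakutani,KLS}. Consider a
quasi-invariant measure on a product of finite sets that is singular to the
uniform one. At almost every point, the square roots of its successive
conditional distributions are equivariant up to square-summable errors,
while their distances from the constants are not square-summable. Strong
convergence lets us copy these vectors into the regular representation,
where they witness amenability.

For a Borel result, the estimates must hold at \emph{every} point of a
prescribed null set, with uniform constants. We achieve this by choosing
the measure as a fixed point. This device comes from Levin's neutral
measures \cite{Levin} and from defensive forecasting \cite{VTS}, and the
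pointwise estimates are modeled on Vovk's randomness criterion \cite{Vovk}.
The outcome is the uniform amenability studied by Elek--Tim\'ar \cite{ET}
and Naryshkin--Vaccaro \cite{NV}. The latter authors proved that it implies
hyperfiniteness for acyclic graphs.

\tableofcontents

\part{Preliminaries}

This part states the known results on which we rely. For descriptive set
theory, including the Lusin--Novikov and Jankov--von Neumann uniformization
theorems, see \cite{Kechris}. References to \cite{CM} follow the numbering
of the arXiv version.

Throughout, $\Gamma$ is the free group on $a$ and $b$, and
$S = \{1, a^{\pm 1}, b^{\pm 1}\}$. A group acting on a set acts on
functions by $(\gamma \cdot f)(v) = f(\gamma^{-1} \cdot v)$. We write
$P(X)$ for the space of Borel probability measures on $X$. Norms without
subscripts are Hilbert space or operator norms.

\section{Hyperfiniteness}

We use the following facts without further comment.

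\begin{proposition}[Dougherty--Jackson--Kechris]
Suppose that $E$ is a countable Borel equivalence relation.
\begin{enumerate}
\item $E$ is hyperfinite if and only if $E \le_B \Ezero$. In this case, $E$
  is Borel reducible to every non-smooth Borel equivalence relation.
\item If $E$ is weakly Borel reducible to a hyperfinite relation, then $E$
  is hyperfinite.
\item If countably many Borel sets on which $E$ is hyperfinite cover its
  domain, then $E$ is hyperfinite.
\end{enumerate}
\end{proposition}

\begin{proof}
These results of \cite{DJK}, the first of which also uses \cite{HKL}, are
collected in \cite[Part 1, \S3]{CM}.
\end{proof}

By Lusin--Novikov, the saturation $[B]_E$ of a Borel set under a countable
relation $E$ is Borel, and $E \res [B]_E \le_B E \res B$.

\begin{proposition} \label{prop:nonsmoothnull}
Suppose that $E$ is a non-smooth Borel equivalence relation on $X$ and
$\mu \in P(X)$. Then $E \res N$ is non-smooth for some $\mu$-null Borel set
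$N$.
\end{proposition}

\begin{proof}
See \cite[Part 1, Proposition 6.1]{CM}.
\end{proof}

\begin{proposition} \label{prop:nonhyperfinite}
Suppose that a free Borel action of $\Gamma$ preserves a Borel probability
measure. Then its orbit equivalence relation is not hyperfinite on any
conull Borel set.
\end{proposition}

\begin{proof}
See \cite[Part 1, Proposition 7.1]{CM}.
\end{proof}

\section{Amenability}

An assignment $x \mapsto q_x$ of countably supported measures is
\emph{Borel} if the function $(x,y) \mapsto q_x(\{y\})$ is Borel. A
countable relation $E$ is \emph{amenable} if there are Borel assignments
$x \mapsto q^n_x \in P([x]_E)$ such that $\|q^n_x - q^n_y\|_1 \to 0$
whenever $x \mathrel{E} y$.

\begin{theorem}[Connes--Feldman--Weiss] \label{thm:CFW}
Amenable countable Borel equivalence relations are measure hyperfinite.
\end{theorem}

\begin{proof}
See \cite{CFW} and \cite[\S2]{JKL}.
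\end{proof}

The usual proof that amenability passes to subrelations (compare
\cite[\S3]{NV}) gives slightly more.

\begin{proposition} \label{prop:pullback}
Suppose that $E$ and $F$ are countable Borel equivalence relations, $\phi$
is a weak Borel reduction of $F$ to $E$, and there are Borel assignments
$z \mapsto q^n_z \in P([\phi(z)]_E)$ such that
$\|q^n_z - q^n_{z'}\|_1 \to 0$ whenever $z \mathrel{F} z'$. Then $F$ is
measure hyperfinite.
\end{proposition}

\begin{proof}
By Lusin--Novikov, the set $\{(y,z) \mid y \mathrel{E} \phi(z)\}$ is the
union of the graphs of Borel partial functions $g_m$, for $m \in \N$. For
$y \in [\phi(z)]_E$, put $\sigma_z(y) = g_m(y)$, where $m$ is least such
that $g_m(y)$ is defined and $F$-related to $z$. The map $\sigma_z$ depends
only on $[z]_F$, and push-forwards do not increase $\ell^1$-distances. So
the measures $(\sigma_z)_* q^n_z$ witness that $F$ is amenable, and Theorem
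\ref{thm:CFW} applies.
\end{proof}

\section{Acyclic graphs}

Let $G$ be a locally finite Borel graph, equipped with its path metric. A
set $B$ of vertices is \emph{$r$-bounded} if the pairs in $B$ at distance
at most $r$ generate an equivalence relation whose classes have uniformly
bounded diameter. The graph has \emph{Borel asymptotic dimension at most
$d$} if, for every $r$, its vertices can be covered by $d+1$ Borel sets
that are $r$-bounded.

\begin{theorem}[Conley--Jackson--Marks--Seward--Tucker-Drob]
\label{thm:asdim}
The graph generated by a bounded-to-one Borel function has Borel asymptotic
dimension at most one. Every locally finite Borel graph of finite Borel
asymptotic dimension generates a hyperfinite equivalence relation.
\end{theorem}

\begin{proof}
See \cite[\S8 and Theorem 1.7]{CJMST}, and \cite[Lemma 3.1]{CJMST} for this
form of the definition.
\end{proof}

The next theorem is from \cite{NV}. We include a proof, based on their idea
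of orienting most of the edges.

\begin{theorem}[Naryshkin--Vaccaro] \label{thm:NV}
Suppose that $G$ is an acyclic Borel graph of bounded degree generating
$E$, and that for all $\epsilon > 0$ there is a Borel assignment
$x \mapsto q_x \in P([x]_E)$ with $\|q_x - q_y\|_1 \le \epsilon$ for all
$(x,y) \in G$. Then $E$ is hyperfinite.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:asdim}, it is enough to cover the vertices by three
$r$-bounded Borel sets, for a given integer $r \ge 1$. Set $R = 3r+1$ and
fix an assignment for $\epsilon = 1/(100R)$.

For a directed edge $e = (x,y)$, let $H_e$ be the set of points of $[x]_E$
closer to $y$ than to $x$. The \emph{weight} of $e$ is
$(q_x(H_e) + q_y(H_e))/2$, so the weights of the two directions of an edge
sum to one. Comparing each weight with $q_v(H_e)$ gives the following.
\begin{itemize}
\item[$(\dagger)$] If at most three directed edges have pairwise disjoint
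  sets $H_e$, and their endpoints are within distance $3R$ of a vertex $v$,
  then their total weight is at most $1 + 9R\epsilon < 6/5$.
\end{itemize}

Let $L$ be the graph of edges both of whose directions have weight at least
$2/5$. Every other edge has a unique \emph{heavy} direction, of weight
greater than $3/5$. By $(\dagger)$, the graph $L$ has degree at most two.
Call an edge \emph{deep} if it is the middle edge of an injective $L$-path
with $2R+1$ edges. Measure the distance between edges by their nearest
endpoints. As Borel graphs of bounded degree have Borel maximal independent
sets \cite[\S4]{KST}, there is a Borel set $M$ that is maximal among sets
of deep edges with pairwise distances at least $R$.

Every injective $L$-path $Q$ with $2R+1$ edges contains an edge of $M$.
Indeed, some $e \in M$ is at distance less than $R$ from its middle edge.
If $e$ were not on $Q$, then the vertex $v$ of $Q$ nearest to $e$ would be
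interior to $Q$. Directing $e$ and the two edges of $Q$ at $v$ away from
$v$ would then contradict $(\dagger)$.

So each component of $L \setminus M$ is a path with at most $2R$ edges,
possibly a single vertex. By $(\dagger)$, at most one heavy directed edge
starts in each component. Take its initial vertex as the root of the
component. If there is no such edge, take the least vertex in a fixed Borel
linear order. Let $f$ move each non-root one step towards its root, move
each root along its heavy edge if it has one, and fix the other roots. Then
$f$ is a bounded-to-one Borel function generating $G \setminus M$. By
Theorem \ref{thm:asdim}, the vertices are covered by Borel sets $B_0$ and
$B_1$ that are $r$-bounded for $G \setminus M$.

Let $B_2$ be the set of vertices within $G$-distance $r$ of an endpoint of
an edge in $M$. It is $r$-bounded for $G$ because $R > 3r$. A $G$-path of
length at most $r$ starting outside $B_2$ uses no edge of $M$, so
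$B_0 \setminus B_2$ and $B_1 \setminus B_2$ are also $r$-bounded for $G$.
\end{proof}

\section{Representations}

Let $\lambda$ be the left regular representation of $\Gamma$. We identify
$\C[\Gamma]$ with its image under $\lambda$, whose norm closure is
$C^*_r(\Gamma)$. For a finite set $V$, let $\ell^2_0(V)$ be the orthogonal
complement of the constants in $\ell^2(V)$.

\begin{theorem}[Bordenave--Collins] \label{thm:BC}
Suppose that $a$ and $b$ act on an $n$-element set $V$ by independent
uniformly random permutations, and $\pi_n$ is the resulting representation
of $\Gamma$ on $\ell^2_0(V)$. Then $\|\pi_n(z)\| \to \|\lambda(z)\|$ in
probability as $n \to \infty$, for all $z \in \C[\Gamma]$.
\end{theorem}

\begin{proof}
This is the strong asymptotic freeness theorem of \cite{BC}.
\end{proof}

\begin{proposition} \label{prop:states}
Suppose that $\mathcal{A}$ is a $C^*$-algebra of operators on a Hilbert
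space, containing the identity. Then every positive functional on
$\mathcal{A}$ is a pointwise limit of finite sums of functionals of the
form $Z \mapsto \langle Zv, v \rangle$.
\end{proposition}

\begin{proof}
See \cite[3.4.1]{Dixmier}.
\end{proof}

\part{Tools}

In \S\ref{sec:tempered}, we choose finite actions whose vectors can be
imitated in the regular representation, and define the relations $E_A$. In
\S\ref{sec:neutral}, we use a fixed point to attach almost equivariant
vectors to an arbitrary null set. In \S\ref{sec:equivariance}, we combine
the two to obtain almost equivariant maps into $P(\Gamma)$.

\section{Tempered actions} \label{sec:tempered}

An action of $\Gamma$ on a finite set $V$ is
\emph{$(d,\epsilon)$-tempered} if, for every set $I$ of at most $d$ vectors
in the closed unit ball of $\ell^2_0(V)$, there is a map
$\tau \from I \to \ell^2(\Gamma)$ such that
\[
  \|\tau(\eta)\| = \|\eta\| \quad \text{and} \quad
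  \|\tau(\eta) - s \cdot \tau(\eta')\|^2
    \le \|\eta - s \cdot \eta'\|^2 + \epsilon
\]
for all $\eta, \eta' \in I$ and $s \in S$.

Fix actions of $\Gamma$ on finite sets $W_k$, of strictly increasing prime
cardinalities, whose representations $\pi_k$ on $\ell^2_0(W_k)$ satisfy
\begin{equation} \label{eq:strong}
  \|\pi_k(z)\| \to \|\lambda(z)\| \quad \text{for all } z \in \C[\Gamma].
\end{equation}
Theorem \ref{thm:BC} and a diagonal argument give this for the countably
many $z$ with coefficients in $\mathbb{Q}[i]$. It follows for all $z$
because unitary representations are contractive for the $\ell^1$-norm.

\begin{proposition} \label{prop:tempered}
Suppose that $d \in \N$ and $\epsilon > 0$. Then all but finitely many
$W_k$ are $(d,\epsilon)$-tempered.
\end{proposition}

\begin{proof}
Suppose not. After passing to a subsequence and possibly decreasing $d$, we
have counterexamples $I_k = \{\eta_{k,i} \mid i < d\}$ of cardinality $d$
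for which the limits
\[
  \phi_{ij}(z) = \lim_k \langle \pi_k(z) \eta_{k,j}, \eta_{k,i} \rangle
\]
exist for all $i, j < d$ and $z \in \C[\Gamma]$. By \eqref{eq:strong}, we
have $|\phi_{ij}(z)| \le \|\lambda(z)\|$, so $\phi_{ij}$ extends
continuously to $C^*_r(\Gamma)$. Define a bounded functional on the matrix
algebra $M_d(C^*_r(\Gamma))$ by $\phi(Z) = \sum_{i,j} \phi_{ij}(Z_{ij})$.
If the entries of $Z$ are in $\C[\Gamma]$, then
\[
  \phi(Z^*Z)
    = \lim_k \sum_i \Big\| \sum_j \pi_k(Z_{ij}) \eta_{k,j} \Big\|^2 \ge 0.
\]
By continuity, $\phi$ is positive.

Fix $\delta > 0$. Apply Proposition \ref{prop:states} to the action of
$M_d(C^*_r(\Gamma))$ on $\ell^2(\Gamma)^d$, and evaluate at the matrices
whose only non-zero entry is an element of $S$. This gives $m \in \N$ and
$\xi_i \in \ell^2(\Gamma; \C^m)$ such that
$|\langle s \cdot \xi_j, \xi_i \rangle - \phi_{ij}(s)| < \delta^2$ for all
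$i, j < d$ and $s \in S$. Fix $k$ so large that these inequalities remain
true with $\langle s \cdot \eta_{k,j}, \eta_{k,i} \rangle$ in place of
$\phi_{ij}(s)$. Expanding squared norms, we obtain
\[
  \big| \|\xi_i\| - \|\eta_{k,i}\| \big| \le \delta
  \quad \text{and} \quad
  \|\xi_i - s \cdot \xi_j\|
    \le \|\eta_{k,i} - s \cdot \eta_{k,j}\| + 2\delta.
\]
Both inequalities persist when each $\xi_i$ is replaced by the scalar
function $\gamma \mapsto \|\xi_i(\gamma)\|$. Choose
$\tau(\eta_{k,i}) \in \ell^2(\Gamma)$ of norm $\|\eta_{k,i}\|$ within
distance $\delta$ of this function. Then
\[
  \|\tau(\eta_{k,i}) - s \cdot \tau(\eta_{k,j})\|
    \le \|\eta_{k,i} - s \cdot \eta_{k,j}\| + 4\delta.
\]
The norm on the right is at most $2$. So if
$16\delta + 16\delta^2 \le \epsilon$, then $I_k$ is not a counterexample.
\end{proof}

\begin{proposition} \label{prop:finite}
The action on $W_k$ is transitive for all but finitely many $k$. Each
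$\gamma \in \Gamma \setminus \{1\}$ fixes at most half of $W_k$ for all but
finitely many $k$.
\end{proposition}

\begin{proof}
Non-commuting elements $\gamma, \delta \in \Gamma$ freely generate a
subgroup, so
$\|\lambda(\gamma + \gamma^{-1} + \delta + \delta^{-1})\| < 4$ by
\cite{Kesten}. By \eqref{eq:strong}, for large $k$ this subgroup fixes no
non-zero vector of $\ell^2_0(W_k)$, and is therefore transitive on $W_k$.
This proves the first claim. For the second, let $\delta$ be a conjugate of
$\gamma$ that does not commute with it. The fixed sets of $\gamma$ and
$\delta$ have equal size, and they are disjoint for large $k$.
\end{proof}

For the rest of the paper, fix a subsequence $(V_n)_{n \in \N}$ of
$(W_k)_{k \in \N}$, consisting of transitive actions, such that
\begin{equation} \label{eq:choice}
  V_n \text{ is } \Big( \prod_{m<n} |V_m|, \, 2^{-n} \Big)\text{-tempered}.
\end{equation}
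The last two propositions allow us to choose it recursively. For infinite
$A \subseteq \N$, let $\Gamma$ act diagonally on
$X_A = \prod_{n \in A} V_n$, and let $\mu_A$ be the product of the uniform
probability measures. Let $Y_A$ be the Borel set of points with trivial
stabilizer, and let $E_A$ be the orbit equivalence relation on $Y_A$. The
graph $G_A$ joining each $y \in Y_A$ to $a^{\pm 1} \cdot y$ and
$b^{\pm 1} \cdot y$ is acyclic, so $E_A$ is treeable.

\begin{proposition} \label{prop:basic}
Suppose that $A \subseteq \N$ is infinite. Then $\mu_A$ is atomless,
invariant, and ergodic, $\mu_A(Y_A) = 1$, and $E_A$ is not hyperfinite on
any $\mu_A$-positive Borel set.
\end{proposition}

\begin{proof}
The first two properties are clear. The size of an orbit in a product of
finitely many distinct $V_n$ is divisible by each of the distinct primes
$|V_n|$, so such products are transitive. An invariant Borel subset of
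$X_A$ is therefore independent of every cylinder, hence null or conull. By
Proposition \ref{prop:finite}, each $\gamma \neq 1$ has a null fixed set,
so $Y_A$ is conull. If $E_A$ were hyperfinite on a positive Borel set, then
it would be hyperfinite on the conull saturation of that set, contrary to
Proposition \ref{prop:nonhyperfinite}.
\end{proof}

\section{Neutral measures} \label{sec:neutral}

The result of this section holds for arbitrary finite actions. Its
essential feature is that conditions (2) and (3) have no exceptional
points.

\begin{theorem} \label{thm:neutral}
Suppose that a group $\Delta$ acts on non-empty finite sets $U_n$, for
$n \in \N$, that $T \subseteq \Delta$ is finite and symmetric, and that
$N \subseteq X = \prod_n U_n$ is null for the product $\mu$ of the uniform
probability measures. Then there are functions
$\eta_n \from X \to \ell^2_0(U_n)$ such that:
\begin{enumerate}
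\item $\eta_n(x)$ depends only on $x \res n$, and $\|\eta_n(x)\| \le 1$.
\item $\sum_n \|\eta_n(t \cdot x) - t \cdot \eta_n(x)\|^2
  \le 2 \log(|T| + 3)$ for all $t \in T$ and $x \in X$.
\item $\sum_n \|\eta_n(x)\|^2 = \infty$ for all $x \in N$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $\nu \in P(X)$ and $u \in \prod_{m<n} U_m$, write $\nu[u]$ for the
measure of the cylinder determined by $u$. Fix open sets $O_k \supseteq N$
with $O_0 = X$ and $\mu(O_k) \le 2^{-k}$. Let $\omega$ be the probability
measure proportional to $\sum_k \mu \res O_k$. Set $c = 1/(|T|+3)$ and
\[
  K = \{ \nu \in P(X) \mid \nu[u] \ge c \, \omega[u] \text{ for all } u \}.
\]
This is a non-empty weak$^*$-compact convex set, and its elements are
positive on all cylinders. If $x \in N$, then each $O_k$ contains all
sufficiently small cylinders about $x$. Hence
\begin{equation} \label{eq:blowup}
  \nu[x \res n] / \mu[x \res n] \to \infty
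  \quad \text{for all } \nu \in K \text{ and } x \in N.
\end{equation}

Given $\nu \in K$, $u \in \prod_{m<n} U_m$, and $i \in U_n$, put
\[
  p_u(i) = \nu[u \cat i] / \nu[u]
  \quad \text{and} \quad
  r_u(i) = |U_n| \, p_u(i).
\]
Define positive weights, indexed by $J = T \sqcup \{\flat, \sharp\}$, by
\begin{align*}
  w^t_u(i) &= \sqrt{p_{t \cdot u}(t \cdot i) / p_u(i)}
    \qquad \text{for } t \in T, \\
  w^\flat_u(i) &= \min \{ r_u(i), 4 \}, \\
  w^\sharp_u(i) &= 1 + \min \big\{ (\sqrt{r_u(i)} - 1)^2, 1 \big\}.
\end{align*}
For $j \in J$, set $Z^j_u = \sum_i p_u(i) w^j_u(i)$, and let
$\nu^j \in P(X)$ be determined by
\[
  \nu^j[u \cat i] = \nu^j[u] \, p_u(i) \, w^j_u(i) / Z^j_u.
\]
Each $\nu^j[u]$ is a continuous function of finitely many of the positive
numbers $\nu[v]$. Therefore
\[
  \nu \mapsto c \Big( \omega + \sum_{j \in J} \nu^j \Big)
\]
is a continuous map from $K$ to $K$. By the Schauder--Tychonoff theorem, it
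has a fixed point. From now on, $\nu$ denotes this fixed point, and all of
the above quantities are computed from it.

The inequality $c \, \nu^j[x \res n] \le \nu[x \res n]$ says precisely that
\begin{equation} \label{eq:neutral}
  \prod_{m<n} w^j_{x \res m}(x(m))
    \le \frac{1}{c} \prod_{m<n} Z^j_{x \res m},
\end{equation}
and this holds for all $j \in J$, $n \in \N$, and $x \in X$. Let $\xi_u$ be
the unit vector $\sqrt{p_u} \in \ell^2(U_n)$, and let $\eta_n(x)$ be the
orthogonal projection of $\xi_{x \res n}$ onto $\ell^2_0(U_n)$. Condition
(1) is immediate.

\begin{lemma}
Condition (2) holds.
\end{lemma}

\begin{proof}
For $t \in T$, the definitions give
\[
  Z^t_u = \langle \xi_{t \cdot u}, t \cdot \xi_u \rangle
    = Z^{t^{-1}}_{t \cdot u}
  \quad \text{and} \quad
  w^t_u(i) \, w^{t^{-1}}_{t \cdot u}(t \cdot i) = 1.
\]
Multiplying the instances of \eqref{eq:neutral} for $(t, x)$ and
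$(t^{-1}, t \cdot x)$ therefore yields
$\prod_{m<n} Z^t_{x \res m} \ge c$. As $1 - Z \le -\log Z$ for $Z > 0$, it
follows that
\[
  \sum_{m<n} \|\xi_{(t \cdot x) \res m} - t \cdot \xi_{x \res m}\|^2
    = 2 \sum_{m<n} (1 - Z^t_{x \res m}) \le 2 \log(1/c).
\]
The projections onto the spaces $\ell^2_0(U_m)$ are equivariant
contractions, so the same bound holds for the $\eta_m$.
\end{proof}

For $u$ of length $n$, set
$h_u = |U_n|^{-1} \sum_i (\sqrt{r_u(i)} - 1)^2$.

\begin{lemma} \label{lem:normalizers}
For all $u$, we have $Z^\sharp_u \le 1 + 4h_u$ and
$Z^\flat_u \le 1 + 9h_u$.
\end{lemma}

\begin{proof}
For all $r > 0$,
\begin{align*}
  r \min \{ (\sqrt{r} - 1)^2, 1 \} &\le 4 (\sqrt{r} - 1)^2, \\
  r \min \{ r, 4 \} &\le 2r - 1 + 9 (\sqrt{r} - 1)^2.
\end{align*}
When $r \le 4$, the first is clear, and the second follows from
$(r-1)^2 = (\sqrt{r} + 1)^2 (\sqrt{r} - 1)^2$. When $r \ge 4$, they follow
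from $r \le 4(\sqrt{r} - 1)^2$ and $2r + 1 \le 9r/4$. Now substitute
$r = r_u(i)$ and average over $i \in U_n$, noting that $r_u$ has average
one.
\end{proof}

It remains to verify condition (3). Let $e_n$ be the positive constant unit
vector in $\ell^2(U_n)$. As $0 \le \langle \xi_{x \res n}, e_n \rangle \le 1$,
we have
\[
  h_{x \res n} = 2 \big( 1 - \langle \xi_{x \res n}, e_n \rangle \big)
    \le 2 \big( 1 - \langle \xi_{x \res n}, e_n \rangle^2 \big)
    = 2 \|\eta_n(x)\|^2.
\]
Suppose that $\sum_n \|\eta_n(x)\|^2 < \infty$. By Lemma
\ref{lem:normalizers}, the right side of \eqref{eq:neutral} is then bounded
in $n$ for $j \in \{\flat, \sharp\}$. Put $r_m = r_{x \res m}(x(m))$. The
weight $w^\sharp_{x \res m}(x(m))$ is always at least one, and it equals
two when $r_m \ge 4$. So the case $j = \sharp$ shows that $r_m \ge 4$ for
only finitely many $m$. The case $j = \flat$ shows that
$\prod_{m<n} \min\{r_m, 4\}$ is bounded. Together, these imply that
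\[
  \nu[x \res n] / \mu[x \res n] = \prod_{m<n} r_m
\]
is bounded. By \eqref{eq:blowup}, $x \notin N$.
\end{proof}

\section{Almost equivariance} \label{sec:equivariance}

We will use the following with $k = 1$ to obtain successors, and with
$k = 2$ to distinguish them. The group $\Gamma^k$ acts coordinatewise on
$X_{A_0} \times \cdots \times X_{A_{k-1}}$, and the Cartesian power $S^k$
is a symmetric generating set for it.

\begin{theorem} \label{thm:equivariance}
Suppose that $k \ge 1$, the sets $A_0, \dots, A_{k-1} \subseteq \N$ are
infinite and pairwise disjoint, and $N \subseteq X = \prod_{j<k} X_{A_j}$
is null for $\prod_{j<k} \mu_{A_j}$. Then $N$ is covered by
$\Gamma^k$-invariant Borel sets $D_0, \dots, D_{k-1}$ such that, for all
$j < k$ and $\epsilon > 0$, there is a Borel function
$p \from D_j \to P(\Gamma)$ satisfying
\[
  \|p(t \cdot x) - t_j \cdot p(x)\|_1 \le \epsilon
  \quad \text{for all } t \in S^k \text{ and } x \in D_j.
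\]
\end{theorem}

\begin{proof}
Put $A = \bigcup_{j<k} A_j$, and identify $X$ with $\prod_{n \in A} V_n$,
where $\Gamma^k$ acts on $V_n$ through its $j$th coordinate when
$n \in A_j$. Apply Theorem \ref{thm:neutral} with $T = S^k$, listing the
factors in increasing order of $n$. This gives functions
$\eta_n \from X \to \ell^2_0(V_n)$, for $n \in A$.

The range of $\eta_n$ has at most $\prod_{m<n} |V_m|$ elements. Let
$\tau_n$ be the map on this range provided by \eqref{eq:choice}, and set
$\zeta_n = \tau_n \circ \eta_n$. Then
$\zeta_n \from X \to \ell^2(\Gamma)$ is continuous and
$\|\zeta_n(x)\| = \|\eta_n(x)\| \le 1$. Putting
$C = (2\log(5^k + 3) + 2)^{1/2}$, we also have
\begin{equation} \label{eq:defect}
  \sum_{n \in A_j} \|\zeta_n(t \cdot x) - t_j \cdot \zeta_n(x)\|^2 \le C^2
\end{equation}
for all $j < k$, $t \in S^k$, and $x \in X$. By condition (3) of Theorem
\ref{thm:neutral}, the Borel sets
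\[
  D_j = \Big\{ x \in X \ \Big| \
    \sum_{n \in A_j} \|\zeta_n(x)\|^2 = \infty \Big\}
\]
cover $N$. They are invariant by \eqref{eq:defect} and the triangle
inequality.

Fix $j < k$, and let $\Gamma$ act on $\ell^2(A_j \times \Gamma)$ through
the second coordinate. Define $v_m(x) \in \ell^2(A_j \times \Gamma)$ by
letting $v_m(x)(n, \gamma)$ be $\zeta_n(x)(\gamma)$ when $n < m$, and zero
otherwise. By \eqref{eq:defect},
\[
  \|v_m(t \cdot x) - t_j \cdot v_m(x)\| \le C.
\]
Fix $L > C$. For $x \in D_j$, let $m(x)$ be the least $m$ with
$\|v_m(x)\| \ge L$, and put $v(x) = v_{m(x)}(x)$. Then
$L^2 \le \|v(x)\|^2 \le L^2 + 1$.

\begin{lemma}
Suppose that $t \in S^k$ and $x \in D_j$. Then
\[
  \|v(t \cdot x) - t_j \cdot v(x)\| \le C + \sqrt{2LC + 1}.
\]
\end{lemma}

\begin{proof}
Replacing $(t, x)$ with $(t^{-1}, t \cdot x)$ if necessary, we can assume
that $m = m(x)$ is at most $m(t \cdot x)$. Then $v_m(t \cdot x)$ is an
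orthogonal projection of $v(t \cdot x)$. It lies within distance $C$ of
$t_j \cdot v(x)$, so its norm is at least $L - C$. Hence
\[
  \|v(t \cdot x) - v_m(t \cdot x)\|^2
    \le L^2 + 1 - (L - C)^2 \le 2LC + 1,
\]
and the lemma follows from the triangle inequality.
\end{proof}

Define
$p(x)(\gamma) = \sum_{n \in A_j} |v(x)(n, \gamma)|^2 / \|v(x)\|^2$.
Normalizing two vectors of norm at least $L$ multiplies their distance by
at most $2/L$. Moreover, unit vectors $f$ and $g$ satisfy
$\big\| |f|^2 - |g|^2 \big\|_1 \le 2 \|f - g\|$, by Cauchy--Schwarz.
Therefore
\[
  \|p(t \cdot x) - t_j \cdot p(x)\|_1
    \le 4 \big( C + \sqrt{2LC + 1} \big) / L,
\]
which is at most $\epsilon$ when $L$ is sufficiently large.
\end{proof}

To apply this, we move measures from the group to its orbits. Given
$p \in P(\Gamma)$ and a point $y$ of a $\Gamma$-space, let $p^y$ be the
push-forward of $p$ under $\gamma \mapsto \gamma^{-1} \cdot y$. As
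$(\delta \cdot p)^{\delta \cdot y} = p^y$, we have
\begin{equation} \label{eq:push}
  \|q^{\delta \cdot y} - p^y\|_1 \le \|q - \delta \cdot p\|_1
  \quad \text{for all } p, q \in P(\Gamma) \text{ and } \delta \in \Gamma.
\end{equation}

\part{Applications}

We now prove the theorems of the introduction, in order of logical
dependence. In \S\ref{sec:null}, we identify the sets on which $E_A$ is
hyperfinite. We deduce minimality in \S\ref{sec:successors} and
incomparability in \S\ref{sec:antichains}. These give the results on bases
in \S\ref{sec:bases} and on initial segments in \S\ref{sec:segments}.

\section{Null sets} \label{sec:null}

Together with Proposition \ref{prop:basic}, the following gives Theorem
\ref{intro:null}.

\begin{theorem} \label{thm:null}
Suppose that $A \subseteq \N$ is infinite and $N \subseteq Y_A$ is a
$\mu_A$-null Borel set. Then $E_A \res N$ is hyperfinite.
\end{theorem}

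\begin{proof}
Apply Theorem \ref{thm:equivariance} with $k = 1$, and set
$D = D_0 \cap Y_A$. This is an invariant Borel set containing $N$. Given
$\epsilon > 0$, take the corresponding function $p$, and put
$q_x = p(x)^x$ for $x \in D$. By \eqref{eq:push}, we have
$\|q_{s \cdot x} - q_x\|_1 \le \epsilon$ for all $s \in S$ and $x \in D$.
Theorem \ref{thm:NV}, applied to $G_A \res D$, shows that $E_A \res D$ is
hyperfinite.
\end{proof}

In particular, the two notions of hyperfiniteness agree below $E_A$.

\begin{proposition} \label{prop:agree}
Suppose that $A \subseteq \N$ is infinite and $F$ is a measure-hyperfinite
countable Borel equivalence relation that is weakly Borel reducible to
$E_A$. Then $F$ is hyperfinite.
\end{proposition}

\begin{proof}
Let $\phi \from Z \to Y_A$ be a weak Borel reduction. By Lusin--Novikov,
$Z$ is a countable union of Borel sets on which $\phi$ is injective, so we
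can assume that $\phi$ is injective. Then $B \mapsto \mu_A(\phi(B))$ is a
finite Borel measure on $Z$. Hence there is a Borel set $C \subseteq Z$
such that $F \res C$ is hyperfinite and $\phi(Z \setminus C)$ is
$\mu_A$-null. By Theorem \ref{thm:null}, $F \res (Z \setminus C)$ is weakly
Borel reducible to a hyperfinite relation, so it is hyperfinite as well.
\end{proof}

\section{Successors} \label{sec:successors}

We first adapt the argument of \cite[Part 2, Proposition 4.1]{CM}.

\begin{proposition} \label{prop:absorb}
Suppose that $A \subseteq \N$ is infinite and $B \subseteq Y_A$ is a
$\mu_A$-positive Borel set. Then $E_A \sqcup \Ezero \le_B E_A \res B$.
\end{proposition}

\begin{proof}
Replacing $B$ with its saturation, we can assume that it is invariant and
conull. As $E_A \res B$ is not hyperfinite, it is not smooth. Proposition
\ref{prop:nonsmoothnull} therefore gives a null Borel set $N \subseteq B$
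on which $E_A$ is non-smooth. Since $\mu_A$ is invariant, we can take $N$
to be invariant. By Theorem \ref{thm:null}, the relation
\[
  \big( E_A \res (N \cup (Y_A \setminus B)) \big) \sqcup \Ezero
\]
is hyperfinite, so it has a Borel reduction to $E_A \res N$. Extend this
reduction by the identity on $B \setminus N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:successors}]
By Proposition \ref{prop:basic}, $E_A$ is not measure reducible to
$\Ezero$. By Proposition \ref{prop:absorb}, $\Ezero \le_B E_A$. So $E_A$
lies strictly above $\Ezero$ in both senses.

Suppose that $F$ is a Borel equivalence relation on $Z$ and $\phi$ is a
Borel reduction of $F$ to $E_A$. The set $\phi(Z)$ is analytic, hence
$\mu_A$-measurable. If it is null, then it is contained in a null Borel
set, and Theorem \ref{thm:null} gives $F \le_B \Ezero$. Otherwise, the
Jankov--von Neumann theorem provides a $\mu_A$-measurable right inverse of
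$\phi$, which is Borel on some positive Borel set $B \subseteq \phi(Z)$.
This right inverse reduces $E_A \res B$ to $F$, so $E_A \le_B F$ by
Proposition \ref{prop:absorb}.

Now suppose that $F$ is countable and measure reducible to $E_A$, but not
to $\Ezero$. Fix a Borel probability measure for which $F$ is not
hyperfinite on any conull Borel set, and a conull Borel set $C$ with
$F \res C \le_B E_A$. The previous paragraph gives $E_A \le_B F \res C$,
and hence $E_A \le_B F$.
\end{proof}

\section{Antichains} \label{sec:antichains}

Two weak Borel reductions with a common domain trace out a null subset of
the product of their targets. This observation separates our relations.

\begin{proof}[Proof of Theorem \ref{intro:antichains}]
Suppose first that $A \symdiff B$ is finite. The projections from
$X_{A \cup B}$ to $X_A$ and $X_B$ are then finite-to-one and equivariant.
The set of points projecting into both $Y_A$ and $Y_B$ is conull, so the
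restriction of $E_{A \cup B}$ to it is a non-hyperfinite relation that is
weakly Borel reducible to both $E_A$ and $E_B$.

Suppose now that $A \symdiff B$ is infinite. By symmetry, we can assume
that $B \setminus A$ is infinite. Let $F$ be a countable Borel equivalence
relation on $Z$, with weak Borel reductions $\phi_0$ to $E_A$ and $\phi_1$
to $E_B$. We must show that $F$ is hyperfinite. Define
$\theta \from Z \to X_A \times X_{B \setminus A}$ by
\[
  \theta(z) = \big( \phi_0(z), \, \phi_1(z) \res (B \setminus A) \big).
\]
As $\phi_0$ is countable-to-one, the set $\theta(Z)$ is Borel and has
countable vertical sections. As $\mu_{B \setminus A}$ is atomless, Fubini's
theorem shows that it is null. Let $D_0$ and $D_1$ be the sets given by
Theorem \ref{thm:equivariance} for $A_0 = A$, $A_1 = B \setminus A$, and
$N = \theta(Z)$.

If $z \mathrel{F} z'$, then there exists $\gamma \in \Gamma^2$ such that
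$\phi_j(z') = \gamma_j \cdot \phi_j(z)$ for both $j < 2$, and so
$\theta(z') = \gamma \cdot \theta(z)$. Hence the Borel sets
$Z_j = \theta^{-1}(D_j)$ are $F$-invariant. They cover $Z$, so it suffices
to show that each $F \res Z_j$ is hyperfinite.

Fix $j < 2$. Let $p_n \from D_j \to P(\Gamma)$ be the function
corresponding to $\epsilon = 2^{-n}$, and put
\[
  q^n_z = p_n(\theta(z))^{\phi_j(z)} \quad \text{for } z \in Z_j.
\]
This is a probability measure on the orbit of $\phi_j(z)$. Suppose that
$z, z' \in Z_j$ and $\gamma$ are as above, and write $\gamma$ as a product
of $\ell$ elements of $S^2$. By \eqref{eq:push} and the invariance of
$D_j$,
\[
  \|q^n_{z'} - q^n_z\|_1
    \le \|p_n(\gamma \cdot \theta(z)) - \gamma_j \cdot p_n(\theta(z))\|_1
    \le \ell \, 2^{-n}.
\]
Proposition \ref{prop:pullback}, applied to $\phi_j \res Z_j$, shows that
$F \res Z_j$ is measure hyperfinite. It is therefore hyperfinite by
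Proposition \ref{prop:agree}.
\end{proof}

\begin{proposition} \label{prop:incomparable}
Suppose that $A$, $B$, and $A \symdiff B$ are infinite subsets of $\N$.
Then every countable Borel equivalence relation that is measure reducible
to both $E_A$ and $E_B$ is measure hyperfinite. In particular, $E_A$ and
$E_B$ are incomparable under measure reducibility.
\end{proposition}

\begin{proof}
Every Borel probability measure has a conull Borel set on which the
relation is Borel reducible to both $E_A$ and $E_B$. By Theorem
\ref{intro:antichains}, it is hyperfinite on this set. The last claim
follows because neither $E_A$ nor $E_B$ is measure hyperfinite.
\end{proof}

\section{Bases} \label{sec:bases}

Fix a bijection $\iota \from 2^{<\N} \to \N$, and set
$A(c) = \{\iota(c \res n) \mid n \in \N\}$ for $c \in 2^\N$. These sets are
infinite and have pairwise finite intersections. The following contains
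both Theorem \ref{intro:bases} and the anti-basis theorem of \cite{CM}.

\begin{theorem}
Suppose that $\mathcal{B}$ is a basis for one of the following:
\begin{enumerate}
\item The non-hyperfinite countable Borel equivalence relations under Borel
  reducibility.
\item The Borel equivalence relations strictly above $\Ezero$ under Borel
  reducibility.
\item The non-measure-hyperfinite countable Borel equivalence relations
  under measure reducibility.
\item The non-hyperfinite countable Borel equivalence relations under weak
  Borel reducibility.
\end{enumerate}
Then $|\mathcal{B}| \ge 2^{\aleph_0}$. In the first three cases, each of
the pairwise incomparable relations $E_{A(c)}$ is bi-reducible, in the
relevant sense, with an element of $\mathcal{B}$.
\end{theorem}

\begin{proof}
Every $E_{A(c)}$ belongs to all four classes, so it has a lower bound in
$\mathcal{B}$. In the first three cases, Theorem \ref{intro:successors}
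shows that this lower bound is bi-reducible with $E_{A(c)}$. By Proposition
\ref{prop:incomparable}, distinct $c$ then give distinct elements of
$\mathcal{B}$. In the fourth case, Theorem \ref{intro:antichains} shows
that each element of $\mathcal{B}$ lies below $E_{A(c)}$ for at most one
$c$.
\end{proof}

\section{Initial segments} \label{sec:segments}

Fix pairwise disjoint infinite sets $A_i \subseteq \N$, for $i \in \N$.
Given $\kappa \in (\N \cup \{\aleph_0\})^\N$, let $F_\kappa$ be the
disjoint union of $\Ezero$ with $\kappa(i)$ copies of $E_{A_i}$ for each
$i$. The following gives Theorem \ref{intro:segments}.

\begin{theorem}
Suppose that $\kappa, \kappa' \in (\N \cup \{\aleph_0\})^\N$. Then
$F_\kappa \le_B F_{\kappa'}$ if and only if $\kappa(i) \le \kappa'(i)$ for
all $i$. Moreover, every non-smooth countable Borel equivalence relation
$F \le_B F_{\kappa'}$ is Borel bi-reducible with a relation of this form.
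\end{theorem}

\begin{proof}
Coordinatewise domination clearly gives a reduction. Conversely, suppose
that $\phi$ is a Borel reduction of $F_\kappa$ to $F_{\kappa'}$, and
consider a copy of $E_{A_i}$ in $F_\kappa$. By ergodicity, $\phi$ sends a
conull invariant Borel subset of this copy into a single summand of
$F_{\kappa'}$. The relation on this subset is not hyperfinite. So the
summand is a copy of $E_{A_i}$, by Theorem \ref{intro:antichains}, and the
saturation of the image is conull in it, by Theorem \ref{thm:null} and
ergodicity. The images of distinct copies have disjoint saturations, so
distinct copies are assigned distinct summands. Thus
$\kappa(i) \le \kappa'(i)$.

For the last claim, Lusin--Novikov shows that $F$ is Borel bi-reducible
with the restriction of $F_{\kappa'}$ to an invariant Borel set $B$. In
each copy of $E_{A_i}$, the set $B$ is null or conull. Let $\kappa(i)$ now
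denote the number of copies in which it is conull. By Theorem
\ref{thm:null}, the relation is hyperfinite on the part of $B$ outside all
these copies, so $F \le_B F_\kappa$. If $\kappa$ is identically zero, then
$F_\kappa = \Ezero \le_B F$ because $F$ is non-smooth. Otherwise, applying
Proposition \ref{prop:absorb} in each of these copies gives
$F_\kappa \le_B F$.
\end{proof}

\end{document}
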